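# The homeomorphism type and Cantor–Bendixson rank of the space of marked groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every effectively closed subset of Cantor space is computably homeomorphic to a clopen subset of the space $\mathcal G_2$ of 2‑generated marked groups. It follows that the spaces $\mathcal G_d$, for $d\ge2$, are all homeomorphic to one explicit space, and that their Cantor–Bendixson rank is the Church–Kleene ordinal $\omega_1^{CK}$. The previous lower bound was $\omega^\omega$. We also answer questions of Azuelos–Gaboriau, of Cornulier–Guyot–Pitsch, and of Rauzy. The proof carries out, inside a finite presentation, the kind of waiting argument that underlies the Kreisel–Lacombe–Shoenfield–Tseitin theorem.

## 1. Introduction

For a countable group $G$, let $\operatorname{Sub}(G)\subseteq 2^G$ be its compact space of subgroups, and let $\mathcal N(G)$ be the subspace of normal subgroups. Grigorchuk's *space of marked groups* [Gr] is $\mathcal G_d=\mathcal N(F_d)$, where $F_d$ is free of rank $d$ and $N$ stands for the quotient $F_d/N$.

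Write $V^{(\alpha)}$ for the iterated Cantor–Bendixson derivatives of a space $V$. A point has *rank* $\alpha$ if it lies in $V^{(\alpha)}\setminus V^{(\alpha+1)}$. The *Cantor–Bendixson rank* of $V$ is the least $\alpha$ with $V^{(\alpha)}=V^{(\alpha+1)}$.

### Previous results

Grigorchuk and Samarakoon list the determination of the Cantor–Bendixson rank of $\mathcal G_d$ among the fundamental questions about these spaces [GS, §7]. To our knowledge, the best result is due to Cornulier [Co]. For every $\alpha<\omega^\omega$ he constructed a finitely presented 2‑generated group of rank $\alpha$. Thus $\mathcal G_d$ has rank at least $\omega^\omega$ for $d\ge 2$. He asked whether the rank exceeds $\omega^\omega$. He also left open whether it depends on $d$, and how to identify $\mathcal G_d$ as a topological space.

Three related questions have been asked.

* Azuelos and Gaboriau asked for the supremum of the ranks of $\operatorname{Sub}(G)$ over finitely presented groups $G$ [AG, Question 7.1].
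* Cornulier, Guyot and Pitsch used groups with unsolvable word problem to show that isolated points are not dense. They asked whether every finitely generated group with *solvable* word problem is a limit of isolated groups [CGP, Question 1].
* Rauzy showed that the continuity theorems of Kreisel–Lacombe–Shoenfield–Tseitin (KLST) and Moschovakis do not apply to marked groups. He asked whether every function computable from word problem algorithms is nevertheless continuous [Ra, §1].

### New results

A *$\Pi^0_1$ class* is a subset of Cantor space whose complement is a computably enumerable (c.e.) union of cylinders.

**Theorem 1.** *Every $\Pi^0_1$ class is computably homeomorphic to a clopen subset of $\mathcal G_2$.*

Let $P_0,P_1,\dots$ be the standard enumeration of the $\Pi^0_1$ classes, and put
$$\mathbb U=\{0^\omega\}\cup\bigcup_{i\ge0}0^i1P_i .$$
This is the one-point compactification of their disjoint union.

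**Theorem 2.** *For every finite $d\ge2$, the space $\mathcal G_d$ is computably homeomorphic to $\mathbb U$. The same holds for $\operatorname{Sub}(F_2\times F_2)$, and for $\mathcal N(G)$ whenever $G$ is finitely presented and maps onto $F_2$.*

Recall that $\omega_1^{CK}$ is the least noncomputable ordinal.

**Theorem 3.** *For every finite $d\ge2$, the Cantor–Bendixson rank of $\mathcal G_d$ is $\omega_1^{CK}$. Every $\alpha<\omega_1^{CK}$ is the rank of a finitely presented 2‑generated group. The supremum of the ranks of $\operatorname{Sub}(G)$ over finitely presented $G$ is also $\omega_1^{CK}$, and is attained by $F_2\times F_2$.*

The other two questions have negative answers.

**Theorem 4.**

1. *Some finitely presented group with solvable word problem is not a limit of isolated groups.*
2. *There is a finitely presented $\Lambda\in\mathcal G_2$ with solvable word problem such that:*
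   * *$\Lambda$ is a limit of other marked groups with solvable word problem;*
   * *an algorithm decides, given any program solving the word problem of a group in $\mathcal G_2$, whether that marked group is $\Lambda$.*

### Method and credit

The guiding idea comes from Bauer's account [Ba, §§4–5] of Spreen's proof of the KLST theorem. There, a procedure is run on arbitrary sets, including sets that do not describe points of the space. It is applied to a family indexed by a waiting time in $\mathbb N_\infty=\mathbb N\cup\{\infty\}$, and the recursion theorem ties the finite stages to the limit. We use this method in classical mathematics, without assuming any result of [Ba].

Our procedure solves word problems, and we iterate it on arbitrary sets of words. The recursion theorem makes all the resulting sets normal subgroups. We record the waiting time in the group itself, so that an endomorphism advances it by one. In the mapping torus of this endomorphism, finitely many relations then force the waiting time to be $\infty$.

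Mapping tori, and self-reference made well founded by long codes, also appear in OpenAI's proof of the Boone–Higman conjecture [OA]. That work embeds a single group with solvable word problem. Here we prescribe a whole space of quotients, which may contain no computable point. We use no result of [OA].

Section 3 uses Higman's rope trick [Hi], and Section 5 uses a wreath product device of B. H. and H. Neumann [NN]. Theorems 1 and 2 are analogous to Hanf's results on first-order logic [Ha].

## 2. Conventions and quoted results

We use Kleene's recursion theorem, Britton's lemma, and two standard consequences of compactness for a $\Pi^0_1$ class $P$:

* The relation $P\subseteq U$ is c.e. in a finite description of the clopen set $U$.
* A computable injection from $P$ to Cantor space has $\Pi^0_1$ image and a computable inverse.

For finitely presented $G$, we identify subgroups with their preimages in a free group of finite rank. Then $\operatorname{Sub}(G)$ and $\mathcal N(G)$ are $\Pi^0_1$ classes. If $G'$ is a finitely presented quotient of $G$, then $\mathcal N(G')$ is clopen in $\mathcal N(G)$, because the kernel is finitely normally generated.

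We quote three further results.

**Fact A** ([BORS, Theorem 1.1]). *Every finitely generated group $K$ with solvable word problem embeds in a finitely presented group $A$ with solvable word problem so that $|k|_K\le c|k|_A$ for some constant $c$ and all $k\in K$.*

The cited theorem gives an embedding of bounded distortion into a group with isoperimetric function $n^2T(n^2)^4$. Here $T$ bounds the time needed for the word problem of $K$, and $T^4$ is superadditive. Taking $T$ computable gives Fact A.

**Fact B** (Greendlinger's lemma, [LS, Theorem V.9.3]). *Let a symmetrized subset of a free product satisfy $C'(\lambda)$, with $\lambda\le1/6$. Every nontrivial element of its normal closure contains, in its normal form, a part of a cyclically reduced relator $r$ having more than $(1-3\lambda)|r|$ syllables.*

**Fact C** (Kreisel [Kr]; see also [CCSSW]). *A $\Pi^0_1$ class has Cantor–Bendixson rank at most $\omega_1^{CK}$.*

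### Local procedures

A *weighted alphabet* is a computable set of letters with computable positive integer weights. The weight $\|w\|$ of a group word is the sum of the weights of its letters, with a letter and its inverse having the same weight. Finite alphabets have all weights equal to 1, so that $\|w\|=|w|$. Elements of free groups are represented by reduced words.

An *oracle* is an arbitrary subset of the free group on a weighted alphabet. An oracle procedure is *$c$‑local* if, for **every** oracle and every input word $w$, it halts and makes only queries of weight at most $c\|w\|$. Answering the queries of a $c$‑local procedure with a $c'$‑local procedure gives a $cc'$‑local procedure.

For a quotient $G$ of a free group, "with oracle $G$" means that the oracle is the kernel of the quotient map.

## 3. Enforcing implications by finitely many relations

Let $F_\infty$ be free on $x_1,x_2,\dots$, with $\|x_i\|=i$. An *implication* is a pair $(u,v)\in F_\infty\times F_\infty$ with $u\ne1$. A set $N\subseteq F_\infty$ *respects* it if $u\in N$ implies $v\in N$. Let $W_0,W_1,\dots$ be the standard enumeration of the c.e. sets of implications. The trivial subgroup respects every $W_e$.

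**Proposition 5.** *There are a finite alphabet $Y$, a letter $t\in Y$, a finite set $R\subseteq F(Y)$ and an integer $C\ge1$ with the following property. Uniformly in $e$, one can compute a homomorphism $\eta_e:F_\infty\to F(Y)$ and a $C$‑local procedure $\Phi_e$, with inputs in $F(Y)$ and oracles $N\subseteq F_\infty$. The accepted set $\Phi_e(N)$ always contains $1$, and:*

* **(a)** *If $R\subseteq M\trianglelefteq F(Y)$, then $\eta_e^{-1}(M)$ respects $W_e$.*
* **(b)** *If $N\trianglelefteq F_\infty$ respects $W_e$, then $R\subseteq\Phi_e(N)\trianglelefteq F(Y)$ and $\eta_e^{-1}(\Phi_e(N))=N$.*
* **(c)** *For $N$ as in (b), the element $t$ is nontrivial in $F(Y)/\Phi_e(N)$, and commutes there with no nontrivial element of the image of $\eta_e$.*
* **(d)** *If $N_1\subseteq N_2$ are both as in (b), then $\Phi_e(N_1)\subseteq\Phi_e(N_2)$.*

It is essential that $Y$ and $C$ do not depend on $e$. We therefore treat all indices at once.

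Let $X=\{x_{e,i}:e\ge0,\ i\ge1\}$, with $\|x_{e,i}\|=i$. Define $\iota_e:F_\infty\to F(X)$ by $x_i\mapsto x_{e,i}$. Fix a computable enumeration $(u_j,v_j)_{j\ge1}$ of all pairs $(\iota_e(u),\iota_e(v))$ with $e\ge0$ and $(u,v)\in W_e$.

Call a quotient $G$ of $F(X)$ *admissible* if, for every $j$, the equality $u_j=1$ in $G$ implies $v_j=1$ in $G$. The group $F(X)$ itself is admissible.

### 3.1. Small cancellation

Introduce letters $a_{j,i}$, for $j\ge1$ and $1\le i\le100$, of weight $m_j=\|u_j\|+\|v_j\|$. Put
$$r_j=v_j\prod_{i=1}^{100}a_{j,i}^{-1}\,u_j\,a_{j,i}.$$
This word consists of 301 *blocks*, each equal to $v_j$, $u_j$ or some $a_{j,i}^{\pm1}$. Each block has weight at most $m_j$.

Let $B(G)$ be the free product of $G$ and the infinite cyclic groups $\langle a_{j,i}\rangle$. Define
$$D(G)=B(G)/\langle\!\langle r_j:j\ge1\rangle\!\rangle.$$
In every homomorphic image of $D(G)$, the equality $u_j=1$ implies $v_j=1$.

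**Lemma 6.** *If $G$ is admissible, then $G$ embeds in $D(G)$. A single $302$‑local procedure solves the word problem of $D(G)$ with oracle $G$, for all admissible $G$.*

*Proof.* If $u_j=1$ in $G$, then $r_j=1$ in $B(G)$, by admissibility. Every other $r_j$ is cyclically reduced in $B(G)$ and has 300 or 301 syllables. We show that the symmetrization of these relators satisfies $C'(1/30)$.

Its members are cyclic permutations of the $r_j^{\pm1}$, possibly with one syllable split between the two ends. Any five consecutive syllables of the cyclic word $r_j^{\pm1}$ contain some $a_{j,i}$ followed, directly or after $v_j^{\pm1}$, by $a_{j,i'}^{-1}$. Here $i'\equiv i\pm1\pmod{100}$, according to the exponent of $r_j$. These five syllables therefore determine $j$, the exponent, and their own position in the cyclic word.

If two members share a piece of at least seven syllables, their first six syllables agree. Syllables two to six determine the cyclic word and the position, and the first syllable determines the splitting. So the two members are equal. Hence pieces have at most six syllables, and $C'(1/30)$ holds. By Fact B, $G$ embeds in $D(G)$.

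The procedure applies the following moves to the input $w$, in some fixed order, as long as possible. It accepts if the result is the empty word.

1. Delete a subword $a_{j,i}^{\pm1}a_{j,i}^{\mp1}$, or a nonempty subword over $X$ that the oracle declares trivial.
2. Let $q$ be a subword containing a letter $a_{j,i}^{\pm1}$, and let $r'r''$ be a cyclic permutation of the word $r_j^{\pm1}$ with $\|r''\|<\|q\|$. If repeated use of move 1 reduces $q(r')^{-1}$ to the empty word, replace $q$ by $(r'')^{-1}$.

For any oracle, there are finitely many candidate moves at each step, and each move decreases weight. So the procedure halts. In move 2 we have $\|r_j\|\le301m_j\le301\|w\|$. All queries thus have weight at most $302\|w\|$.

Now take the oracle to be an admissible $G$. Move 1 alone solves the word problem of $B(G)$, and both moves preserve the element of $D(G)$. Suppose a nonempty word is trivial in $D(G)$ and admits no move 1. It is then in normal form in $B(G)$.

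Apply Fact B and discard the two end syllables of the part it provides. We obtain a subword $q$ representing at least 269 consecutive syllables of a cyclic word $r_j^{\pm1}$. At least 134 of these syllables are letters $a_{j,i}^{\pm1}$, so $\|q\|\ge134m_j$. The complementary word $r''$ has at most 32 blocks, so $\|r''\|\le32m_j$. Hence move 2 applies, and the procedure is correct. ∎

### 3.2. A local form of the rope trick

Fix the following data:

* a group $A$ with finite generating set $S$ and solvable word problem;
* a subgroup $L\le A$ with decidable membership;
* a weighted alphabet $Z$;
* a computable map $\theta$ from the $S$‑words representing elements of $L$ to $Z$‑words, with $\|\theta(\sigma)\|\le c|\sigma|$.

Call a quotient $Q$ of $F(Z)$ *suitable* if $\theta$ induces a surjective homomorphism $\psi:L\to Q$. For such $Q$, form the HNN extension
$$Q^\sharp=\big\langle A\times Q,\ s\ \big|\ s^{-1}(l,1)s=(l,\psi(l))\quad(l\in L)\big\rangle .$$
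Identify $A$ with $A\times1$. Then
$$l^{-1}s^{-1}ls=(1,\psi(l)),\tag{1}$$
so $S\cup\{s\}$ generates $Q^\sharp$. A quotient map $Q_1\to Q_2$ of suitable groups that respects $Z$ induces a quotient map $Q_1^\sharp\to Q_2^\sharp$ that respects $S\cup\{s\}$. By Britton's lemma, $s\neq1$, and $s$ commutes with no nontrivial element of $1\times Q$.

**Lemma 7.** *A single $2c$‑local procedure solves the word problem of $Q^\sharp$ over $S\cup\{s\}$ with oracle $Q$, for all suitable $Q$.*

*Proof.* Store the input $w$ as a sequence of letters $s^{\pm1}$ separated by pairs $(\sigma,q)$, where $\sigma$ is an $S$‑word and $q$ is a $Z$‑word. Initially each $q$ is empty. Whenever $\sigma$ represents an element of $L$, allow the reductions
$$s^{-1}(\sigma,q)s\longmapsto(\sigma,\theta(\sigma))\quad\text{if the oracle declares }q\text{ trivial},$$
$$s(\sigma,q)s^{-1}\longmapsto(\sigma,1)\quad\text{if the oracle declares }q\,\theta(\sigma)^{-1}\text{ trivial}.$$
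After each reduction, concatenate adjacent pairs coordinatewise, without cancelling letters. When no reduction applies, accept exactly when no $s^{\pm1}$ remains and both coordinates are trivial. For suitable $Q$, this is correct by Britton's lemma.

For any oracle, each reduction removes two stable letters, so the procedure halts. The total length of the words $\sigma$ never exceeds $|w|$. Reductions and concatenations preserve the inequality $\|q\|\le c|\sigma|$. Hence all queries have weight at most $2c|w|$. ∎

### 3.3. Proof of Proposition 5

We apply §3.2 twice.

**First application: three generators.** List the letters of $X\cup\{a_{j,i}\}$ computably and without repetition as $z_1,z_2,\dots$. In the free group $F(b_1,b_2)$, put
$$\beta_n=b_2^{-n}\,b_1^{\|z_n\|}\,b_2^{n}.$$
The conjugates $b_2^{-n}b_1b_2^n$, for $n\in\mathbb Z$, form a basis of the normal closure of $b_1$. Hence the $\beta_n$ freely generate a subgroup $L$ with decidable membership.

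Let $\theta$ rewrite an element of $L$ as a reduced word in the $\beta_n$, and then replace each $\beta_n$ by $z_n$. No letter $b_1^{\pm1}$ cancels when a reduced word in the $\beta_n$ is expanded. Thus $\|\theta(\sigma)\|\le|\sigma|$.

Each $D(G)$ is suitable. Put $K(G)=D(G)^\sharp$, and call its stable letter $b_3$. By Lemmas 6 and 7, the group
$$K_*=K(F(X))=\langle b_1,b_2,b_3\rangle$$
has solvable word problem. Every $K(G)$ is a marked quotient of $K_*$.

**Second application: finitely many relations.** By Fact A, embed $K_*$ in a finitely presented group $A=\langle S\mid R_A\rangle$ with solvable word problem, with integer distortion constant $c$. We may assume $b_1,b_2,b_3\in S$.

Take $L=K_*$ and $Z=\{b_1,b_2,b_3\}$. Given an $S$‑word $\sigma$, search the $Z$‑words of length at most $c|\sigma|$ for one equal to $\sigma$ in $A$. This decides membership in $L$ and defines $\theta$.

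Each $K(G)$ is suitable, with $\psi$ the quotient map. Put $H(G)=K(G)^\sharp$, call its stable letter $t$, and let $Y=S\cup\{t\}$. For admissible $G$, we have embeddings
$$G\le D(G)\le K(G)\cong1\times K(G)\le H(G).\tag{2}$$
Composing our three procedures gives one $C$‑local procedure for the word problem of $H(G)$ with oracle $G$, where $C=302\cdot2\cdot2c$. We let it accept the empty word without any query.

Put $\hat b_i=b_i^{-1}t^{-1}b_it\in F(Y)$, and define
$$R=R_A\cup\{[\hat b_i,y]:1\le i\le3,\ y\in S\}.$$
By (1), $\hat b_i$ represents $(1,b_i)$ in $H(G)$. So $R$ holds in $H(G)$.

In any group satisfying $R$, every word $w$ in three variables satisfies
$$t^{-1}w(b_1,b_2,b_3)t=w(b_1,b_2,b_3)\,w(\hat b_1,\hat b_2,\hat b_3).$$
If $w$ is a relator of $K_*$, then $w(b_1,b_2,b_3)=1$ follows from $R_A$, and hence $w(\hat b_1,\hat b_2,\hat b_3)=1$. Therefore $b_i\mapsto\hat b_i$ defines a homomorphism $K_*\to\langle Y\mid R\rangle$.

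**Definition of $\eta_e$, and part (a).** If $x_{e,i}=z_n$, let $\eta_e(x_i)$ be the word $\beta_n^{-1}b_3^{-1}\beta_nb_3$ with every $b_k$ replaced by $\hat b_k$. Suppose $R\subseteq M\trianglelefteq F(Y)$. By (1), the map induced by $\eta_e$ factors as
$$F_\infty\xrightarrow{\ \iota_e\ }F(X)\to D(F(X))\to K_*\to F(Y)/M.$$
Because of the relators $r_j$, its kernel respects $W_e$.

**Definition of $\Phi_e$, and parts (b)–(d).** Let $\rho_e:F(X)\to F_\infty$ send $x_{e,i}$ to $x_i$ and all other letters to 1. It does not increase weight. Define $\Phi_e$ to be the above $C$‑local procedure, run with oracle $\rho_e^{-1}(N)$.

If $N\trianglelefteq F_\infty$ respects $W_e$, then $G=F(X)/\rho_e^{-1}(N)\cong F_\infty/N$ is admissible. So $\Phi_e(N)$ is the kernel of $F(Y)\to H(G)$, and $\eta_e$ induces the embedding (2). This proves (b). Parts (c) and (d) follow from the observations after (1), together with the fact that a marked quotient map $G_1\to G_2$ induces one $D(G_1)\to D(G_2)$. ∎

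## 4. The waiting argument

In this section and the next, fix a nonempty $\Pi^0_1$ class $P\subseteq2^{\mathbb N}$ that is **linearly ordered by inclusion**.

Among the letters $x_i$ with $i>2C$, choose computably distinct letters
$$y'\quad(y\in Y),\qquad g_n,\ h_n\quad(n\in\mathbb N),$$
such that $\|g_n\|,\|h_n\|>n$. The $g_n$ will record a point of $P$, and the $h_n$ will record time.

For $w\in F(Y)$, let $w'\in F_\infty$ be its copy in the primed letters. Let $\pi:F_\infty\to F(Y)$ send each $y'$ to $y$ and every other letter to 1.

Given any sets $M\subseteq F(Y)$ and $p\subseteq\mathbb N$, and any $k\in\mathbb N_\infty$, let $N(M,p,k)$ consist of those $u\in F_\infty$ such that:

* $\pi(u)\in M$;
* the exponent sum of $g_n$ in $u$ is zero for every $n\notin p$;
* the exponent sum of $h_n$ in $u$ is zero for every $n>k$.

This set increases with $M$ and $p$. It is a normal subgroup whenever $M$ is.

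For an index $e$, which we omit from the notation, define for finite $k$
$$M_{p,0}=\{1\},\qquad N_{p,k}=N(M_{p,k},p,k),\qquad M_{p,k+1}=\Phi_e(N_{p,k}).\tag{3}$$
These sets are defined for every $e$, since $\Phi_e$ halts on every oracle. They need not yet be subgroups.

**Lemma 8.** *Whether $w\in M_{p,k}$ can be computed from $e,w,k$ and $p\cap[0,C|w|]$. The answer is the same for all $k\ge(C+1)|w|$.*

*Proof.* Any query $u$ made by $\Phi_e$ on input $w$ has weight at most $C|w|$. Thus $|\pi(u)|\le|w|/2$, and $u$ contains $g_n$ or $h_n$ only for $n<C|w|$. The first assertion follows by induction on $k$.

For the second assertion, induct on $|w|$. The identity lies in every $M_{p,k}$. Suppose $|w|\ge1$ and $k\ge(C+1)|w|$. For every possible query $u$, we have
$$k-1\ge C|w|\qquad\text{and}\qquad k-1\ge(C+1)|\pi(u)|.$$
By the first inequality, $u$ satisfies the condition on the $h_n$ in the definition of $N_{p,k-1}$. By the second inequality and induction, the truth of $\pi(u)\in M_{p,k-1}$ does not depend on $k$. So none of the oracle's answers depends on $k$. ∎

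Let $M_{p,\infty}$ be the pointwise limit of the $M_{p,k}$, and put $N_{p,\infty}=N(M_{p,\infty},p,\infty)$. Lemma 8 gives the following.

> **(S)** Whether $u\in N_{p,k}$ can be computed from $e,u,k$ and $p\cap[0,C\|u\|]$. The answer is the same for all $k$ with $(C+1)\|u\|\le k\le\infty$.

A halting computation makes finitely many queries. Hence the last equation of (3) also holds for $k=\infty$, with $\infty+1=\infty$.

Let $T_e$ be the set of implications respected by $N_{p,k}$ for all $p\in P$ and all $k\in\mathbb N_\infty$. For a given implication, (S) shows that only finitely many $k$ need to be considered. It also shows that membership in $T_e$ has the form $P\subseteq U$, where the clopen set $U$ is computable from $e$ and the implication. So $T_e$ is c.e., uniformly in $e$.

By the recursion theorem, **fix $e$ such that**
$$W_e=T_e.$$
Write $\eta=\eta_e$, $M_p=M_{p,\infty}$ and $N_p=N_{p,\infty}$.

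**Lemma 9.** *For $p\in P$ and $k\in\mathbb N_\infty$, the sets $M_{p,k}$ and $N_{p,k}$ are normal subgroups, and they increase with $p$. Moreover,*
$$R\subseteq M_{p,k+1},\qquad\eta^{-1}(M_{p,k+1})=N_{p,k}.\tag{4}$$

*Proof.* Every $N_{p,k}$ with $p\in P$ respects $T_e=W_e$. If $M_{p,k}$ is a normal subgroup, then so is $N_{p,k}$, and Proposition 5(b) shows that $M_{p,k+1}$ is one too. This proves normality for finite $k$ by induction. The same induction, using Proposition 5(d), proves monotonicity in $p$. Both properties pass to pointwise limits. Now Proposition 5(b) gives (4) for every $k$, including $\infty$. ∎

The definitions also give
$$w'\in N_{p,k}\iff w\in M_{p,k},\qquad g_n\in N_{p,k}\iff n\in p,\qquad h_n\in N_{p,k}\iff n\le k.\tag{5}$$

We need two kinds of implications. The first advances time. The second enforces, after a finite wait, any implication that holds at time $\infty$.

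**Lemma 10.**

1. *For every $n$, the pair $(\eta(h_n)',\,h_{n+1})$ belongs to $W_e$.*
2. *Let $u,v\in F_\infty$, and suppose that $u\in N_p$ implies $v\in N_p$ for all $p\in P$. Then $(h_nu,\,v)\in W_e$ for some $n$.*

*Proof.* (1) Applying Proposition 5(b) to the trivial subgroup shows that $\eta$ is injective. So $\eta(h_n)'\ne1$.

Suppose $\eta(h_n)'\in N_{p,k}$ with $p\in P$. By (5), $\eta(h_n)\in M_{p,k}$, and hence $k\ne0$. By (4), $h_n\in N_{p,k-1}$, where $\infty-1=\infty$. Thus $n+1\le k$, and $h_{n+1}\in N_{p,k}$. The pair therefore lies in $T_e=W_e$.

(2) Choose $n\ge(C+1)\max(\|u\|,\|v\|)$. Then $h_n$ does not occur in $u$, so its exponent sum in $h_nu$ is 1. In particular, $h_nu\ne1$.

Suppose $h_nu\in N_{p,k}$ with $p\in P$. Then $n\le k$, so $h_n\in N_{p,k}$ and $u\in N_{p,k}$. By (S), $u\in N_p$. Hence $v\in N_p$, and (S) gives $v\in N_{p,k}$. This pair also lies in $T_e=W_e$. ∎

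Define an endomorphism $\phi$ of $F(Y)$ by $\phi(w)=\eta(w')$.

**Proposition 11.** *The proper normal subgroups $M$ of $F(Y)$ satisfying*
$$R\cup\{\eta(h_0)\}\subseteq M,\qquad\phi^{-1}(M)=M\tag{6}$$
*are exactly the $M_p$ with $p\in P$. The map $p\mapsto M_p$ is computable, injective and increasing.*

*Proof.* Each $M_p=\Phi_e(N_p)$ is proper by Proposition 5(c). By (4) and (5), it contains $R$ and $\eta(h_0)$, and
$$\phi(w)\in M_p\iff w'\in N_p\iff w\in M_p.$$
The map is injective because $\eta(g_n)\in M_p$ exactly when $n\in p$. It is computable by Lemma 8 and increasing by Lemma 9.

Conversely, let $M$ be a proper normal subgroup satisfying (6). Put $N=\eta^{-1}(M)$. It respects $W_e$ by Proposition 5(a). By (6),
$$w'\in N\iff w\in M.\tag{7}$$
In particular, $N\ne F_\infty$.

We have $h_0\in N$. If $h_n\in N$, then $\eta(h_n)\in M$, so $\eta(h_n)'\in N$ by (7). Lemma 10(1) gives $h_{n+1}\in N$. Thus **every $h_n$ lies in $N$**.

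For $u\in F_\infty$, put
$$O(u)=\{p\in P:u\in N_p\}.$$
This set is clopen in $P$ by (S), and upward closed by Lemma 9. Since $P$ is a chain, the sets $O(u)$ are linearly ordered by inclusion.

If $u\in N$ and $O(u)\subseteq O(v)$, then $v\in N$. Indeed, Lemma 10(2) gives $(h_nu,v)\in W_e$ for some $n$, and $h_nu\in N$. Consequently all the clopen sets
$$O(u)\setminus O(v),\qquad u\in N,\quad v\notin N,$$
are nonempty.

This family is nonempty, since $1\in N\ne F_\infty$. It is closed under finite intersections, since one may take the smallest of the sets $O(u)$ and the largest of the sets $O(v)$ involved. By compactness, some $p\in P$ belongs to all its members. This says that $N=N_p$. By (5) and (7), $M=M_p$. ∎

## 5. A finitely presented group with prescribed quotients

Consider the finitely presented group
$$\Gamma=\big\langle Y,\tau\ \big|\ R,\ \ \eta(h_0),\ \ \tau^{-1}y\tau=\phi(y)\ \ (y\in Y)\big\rangle .$$
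For $p\in P$, condition (6) shows that $\phi$ induces an injective endomorphism of $H_p=F(Y)/M_p$. Let $\Gamma_p$ be the associated ascending HNN extension, with stable letter $\tau$. Let $\Delta_p$ be the kernel of $\Gamma\to\Gamma_p$.

**Lemma 12.**

1. *The normal subgroups of $\Gamma$ not containing $t$ are exactly the $\Delta_p$.*
2. *The map $p\mapsto\Delta_p$ is computable, injective and increasing.*
3. *Each $\Gamma_p$ has trivial centre.*
4. *The image of $Y$ in $\Gamma$ lies in $[\Gamma,\Gamma]$.*

*Proof.* Using $w\tau=\tau\phi(w)$ and $\tau^{-1}w=\phi(w)\tau^{-1}$, any word can be effectively rewritten as $\tau^iw\tau^{-j}$, with $i,j\ge0$ and $w\in F(Y)$. It lies in $\Delta_p$ exactly when $i=j$ and $w\in M_p$. Together with Proposition 11, this proves (2). It also shows that every element of $\Gamma_p$ is conjugate to some $w\tau^k$, with $w\in H_p$ and $k\in\mathbb Z$.

By Proposition 5(c), $t$ is nontrivial in $H_p$ and commutes with no nontrivial element of $\phi(H_p)$. So $t\notin\phi(H_p)$, and no positive power of $\phi$ is an inner automorphism of $H_p$. It follows that:

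> **(∗)** If $w\tau^k$ centralizes $H_p$ in some quotient of $\Gamma_p$ in which $H_p$ embeds, then $k=0$.

(1) We have just seen that $t\notin\Delta_p$. For any $\Delta\trianglelefteq\Gamma$, its preimage $M$ in $F(Y)$ satisfies (6). If $t\notin\Delta$, then $M=M_p$ for some $p\in P$. So $\Gamma/\Delta$ is a quotient of $\Gamma_p$ in which $H_p$ embeds. If $w\tau^k$ becomes trivial in this quotient, then $k=0$ by (∗), and hence $w=1$. Thus $\Delta=\Delta_p$.

(3) A central element of $\Gamma_p$ has the form $w\tau^k$, and $k=0$ by (∗). Then $w=\tau^{-1}w\tau=\phi(w)$ lies in $\phi(H_p)$ and commutes with $t$. Hence $w=1$.

(4) Each $H_p$ is nonabelian, since $t$ does not commute with $\phi(t)\neq1$. So the preimage of $[\Gamma,\Gamma]$ in $F(Y)$ is none of the $M_p$. By Proposition 11, it is all of $F(Y)$. ∎

**Theorem 13.** *Let $P\subseteq 2^{\mathbb N}$ be a nonempty $\Pi^0_1$ class linearly ordered by inclusion. There is an increasing computable homeomorphism from $P$ onto a clopen subset of $\mathcal G_2$. It sends the least element of $P$ to a finitely presented group.*

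*Proof.* List $Y\cup\{\tau\}$ as $\gamma_1,\dots,\gamma_\ell$, and put $n=2^{\ell+2}$. The wreath product
$$\Lambda=\Gamma^n\rtimes\mathbb Z/n\mathbb Z$$
is finitely presented.

*The group $\Lambda$ is 2‑generated.* Let $f\in\Gamma^n$ have entry $\gamma_i$ in coordinate $2^i$, for $1\le i\le\ell$, and entry 1 elsewhere. Let $E$ be the subgroup generated by $f$ and the cyclic shift. It contains the translate $f_i$ of $f$ that moves coordinate $2^i$ to coordinate 0.

The differences $2^k-2^i$, for $k\ne i$, are distinct and nonzero modulo $n$. So for $i\ne j$, the supports of $f_i$ and $f_j$ meet at most in coordinate 0. Thus $[f_i,f_j]$ has entry $[\gamma_i,\gamma_j]$ in coordinate 0 and is trivial elsewhere.

Conjugating by words in the $f_k$, and then shifting, shows that $E\supseteq[\Gamma,\Gamma]^n$. By Lemma 12(4), modulo this subgroup $f$ is just $\tau$ in one coordinate, and its translates generate $(\Gamma/[\Gamma,\Gamma])^n$. Hence $E=\Lambda$.

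We may now regard $\mathcal N(\Lambda)$ as a clopen subset of $\mathcal G_2$. Let $t_0$ be the copy of $t$ in coordinate 0, and consider the clopen set
$$U=\{J\trianglelefteq\Lambda:t_0\notin J\}.$$

*The members of $U$ are exactly the direct powers $\Delta_p^n$.* These powers clearly belong to $U$. Let $J\in U$. By Lemma 12(1), $J$ meets the factor in coordinate 0 in some $\Delta_p$. By shift invariance, it meets every factor in $\Delta_p$. So the image $\bar J$ of $J$ in $\Gamma_p^n\rtimes\mathbb Z/n\mathbb Z$ meets each factor trivially.

Normal subgroups with trivial intersection commute. Hence $\bar J\cap\Gamma_p^n$ is central in $\Gamma_p^n$, and it is trivial by Lemma 12(3). Therefore $\bar J$ centralizes $\Gamma_p^n$. An element outside $\Gamma_p^n$ permutes the nontrivial factors nontrivially, so it cannot centralize $\Gamma_p^n$. Thus $\bar J=1$ and $J=\Delta_p^n$.

By Lemma 12(2), $p\mapsto\Delta_p^n$ is an increasing computable bijection $P\to U$, and hence a computable homeomorphism. Since $U$ is nonempty, $t_0\ne1$ in $\Lambda$. The least element of $U$ is therefore the trivial subgroup, which represents $\Lambda$ itself. ∎

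## 6. Proofs of the main theorems

### Proof of Theorem 1

The empty class is immediate. For a nonempty $\Pi^0_1$ class $Q$, send $x\in Q$ to
$$\{\sigma\in2^{<\omega}:\sigma\le_{\rm lex}x{\restriction}|\sigma|\}.$$
After coding finite strings by integers, this is a computable injection $Q\to2^{\mathbb N}$. It turns the lexicographic order into inclusion. Its image is thus a $\Pi^0_1$ class linearly ordered by inclusion, and Theorem 13 applies. Note that the lexicographically least point of $Q$ is sent to a finitely presented group. ∎

### Proof of Theorem 2

Call a $\Pi^0_1$ class *universal* if every $\Pi^0_1$ class is computably homeomorphic to one of its clopen subsets. Write $\cong$ for computable homeomorphism. A standard absorption argument shows that there is only one universal class up to $\cong$.

For a $\Pi^0_1$ class $Q$, put $Q^*=\{0^\omega\}\cup\bigcup_n0^n1Q$. This is a $\Pi^0_1$ class. Splitting by the first bit gives $Q^*\cong Q^*\sqcup Q$. If $V$ is universal, then for some clopen $V'\subseteq V$,
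$$V\cong V'\sqcup Q^*\cong V'\sqcup Q^*\sqcup Q\cong V\sqcup Q.$$
So any two universal classes satisfy $V_1\cong V_1\sqcup V_2\cong V_2$.

The class $\mathbb U$ is universal by construction, and $\mathcal G_2$ is universal by Theorem 1. If $G$ is finitely presented and maps onto $F_2$, then $\mathcal N(G)$ contains a clopen copy of $\mathcal G_2$, so it is universal. This includes $G=F_d$ for $d\geq2$.

The subgroups of $F_2\times F_2$ containing the diagonal form a clopen set, because the diagonal is finitely generated. They are exactly the groups $\{(x,y):xy^{-1}\in N\}$ with $N\trianglelefteq F_2$. This clopen set is computably homeomorphic to $\mathcal G_2$. So $\operatorname{Sub}(F_2\times F_2)$ is universal too. ∎

### Proof of Theorem 3

The trivial group has rank 0. Let $1\le\alpha<\omega_1^{CK}$, and choose a computable well-ordering of $\mathbb N$ of type $\omega^\alpha$. Its final segments form a $\Pi^0_1$ class $P$ linearly ordered by inclusion.

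Sending $\beta$ to the set of elements in positions at least $\beta$ is a homeomorphism from the ordinal interval $[0,\omega^\alpha]$ onto $P$. The least element $\varnothing$ of $P$ corresponds to $\omega^\alpha$, which has rank $\alpha$. The rank of a point can be computed in any open neighbourhood. Theorem 13 therefore gives a finitely presented group of rank $\alpha$ in $\mathcal G_2$.

Thus $\mathcal G_2$ has rank at least $\omega_1^{CK}$. Fact C gives the reverse inequality, and also bounds the rank of $\operatorname{Sub}(G)$ for every finitely presented $G$. The remaining assertions follow from Theorem 2. ∎

### Proof of Theorem 4

(1) Apply the proof of Theorem 1 to $Q=2^{\mathbb N}$. The point $0^\omega$ is sent to a finitely presented group. This group has solvable word problem, since both the point and the map are computable. It has an open neighbourhood homeomorphic to the Cantor set, so it is not a limit of isolated groups. This conclusion is independent of the marking by [CGP, Lemma 1].

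(2) We use a variant of Post's simple set construction. Related examples, in which programs reveal more than oracles, appear in [HR].

Let $I$ be the set of $n$ for which some program $i$ with $2i<n$ outputs 0 on inputs $0,\dots,n-1$ and outputs 1 on input $n$. The set $I$ is c.e. Each program contributes at most one element, so $|I\cap[0,2k]|\le k$. Hence $I$ has infinite complement. Put
$$P=\{\varnothing\}\cup\{[n,\infty):n\notin I\}.$$
This is a $\Pi^0_1$ class linearly ordered by inclusion. All its points are computable, and $\varnothing$ is not isolated.

If program $i$ computes the characteristic function of some $p\in P$, then
$$p=\varnothing\iff p\cap[0,2i]=\varnothing.\tag{8}$$
Indeed, $p=[n,\infty)$ with $n>2i$ would put $n$ in $I$.

Let $P\to U\subseteq\mathcal G_2$ be the homeomorphism of Theorem 13, and let $\Lambda$ be the image of $\varnothing$. Then $\Lambda$ is finitely presented and has solvable word problem. It is a limit of other members of $U$, all of which have solvable word problem.

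Given a program for the word problem of a group in $\mathcal G_2$, first decide whether the group lies in the clopen set $U$. If it does not, it differs from $\Lambda$. If it does, compose the program with the computable inverse $U\to P$. This produces a program $i$ for the corresponding $p\in P$, and (8) decides whether the marked group is $\Lambda$. ∎

In particular, the characteristic function of $\{\Lambda\}$ is computable from word problem algorithms but is discontinuous. The conclusion of the KLST theorem therefore fails for the space of marked groups.

## References

[AG] P. Azuelos and D. Gaboriau, *Perfect kernel and dynamics: from Bass–Serre theory to hyperbolic groups*, arXiv:2308.05954.

[Ba] A. Bauer, *Spreen spaces and the synthetic Kreisel–Lacombe–Shoenfield–Tseitin theorem*, arXiv preprint, July 2023.

[BORS] J.-C. Birget, A. Yu. Ol'shanskii, E. Rips and M. V. Sapir, *Isoperimetric functions of groups and computational complexity of the word problem*, Ann. of Math. 156 (2002), 467–518.

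[CCSSW] D. Cenzer, P. Clote, R. Smith, R. Soare and S. Wainer, *Members of countable $\Pi^0_1$ classes*, Ann. Pure Appl. Logic 31 (1986), 145–163.

[CGP] Y. de Cornulier, L. Guyot and W. Pitsch, *On the isolated points in the space of groups*, J. Algebra 307 (2007), 254–277.

[Co] Y. Cornulier, *On the Cantor–Bendixson rank of metabelian groups*, Ann. Inst. Fourier 61 (2011), 593–618.

[Gr] R. I. Grigorchuk, *Degrees of growth of finitely generated groups and the theory of invariant means*, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939–985.

[GS] R. Grigorchuk and S. Samarakoon, *Integrable and chaotic systems associated with fractal groups*, arXiv:2012.11724.

[Ha] W. Hanf, *The Boolean algebra of logic*, Bull. Amer. Math. Soc. 81 (1975), 587–589.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961), 455–475.

[HR] M. Hoyrup and C. Rojas, *On the information carried by programs about the objects they compute*, Theory Comput. Syst. 61 (2017), 1214–1236.

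[Kr] G. Kreisel, *Analysis of the Cantor–Bendixson theorem by means of the analytic hierarchy*, Bull. Acad. Polon. Sci. 7 (1959), 621–626.

[LS] R. C. Lyndon and P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[NN] B. H. Neumann and H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 34 (1959), 465–479.

[OA] OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture*, preprint, September 2026, github.com/openai/math.

[Ra] E. Rauzy, *Computable analysis on the space of marked groups*, arXiv:2111.01179.
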